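\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\setlist{nosep,leftmargin=*}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\X}{\mathcal X}
\newcommand{\Rcc}{\mathrm R^{\rm cc}}
\newcommand{\Rdt}{\mathrm R^{\rm dt}}

\title{Round-Preserving Randomized Lifting with Constant-Size Gadgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lifting theorem turns a lower bound for a query problem into a lower bound for its composition with a two-party gadget. The published randomized lifting theorems that cover all partial functions and relations need gadgets that grow with the input length. We prove one with a constant-size gadget for every fixed number of rounds. For each $r$ there is a gadget $g$ such that, for every search problem $S$, the $r$-round randomized communication complexity of $S\circ g^n$ is polynomially equivalent to the randomized query complexity of $S$ with $r$ rounds of adaptivity. Neither the gadget nor the polynomial depends on $n$. For Boolean outer functions, the lower bound also holds for internal information cost.

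The proof replaces one message at a time by one batch of queries. It removes the bias caused by the message coordinate by coordinate, querying a coordinate with probability proportional to its squared bias. A potential based on Fisher information bounds the sum of these probabilities. Minimizing the same potential forces a logarithmic Sobolev inequality, which controls biases that are large only on rare inputs.
\end{abstract}

\section{Introduction}
Let $S$ be a query problem on $n$ bits and let $g:\X\times\X\to\{\pm1\}$ be a two-party function. In the composed problem $S\circ g^n$, Alice and Bob hold $n$ input pairs of $g$ and must solve $S$ on the string $z=(g(x_i,y_i))_{i\le n}$. They can always follow a query algorithm for $S$ and evaluate $g$ whenever it reads a bit. A lifting theorem says that no protocol does much better. Such a theorem settles the composition question for all outer problems at once.

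Two parameters decide how useful the theorem is. One is the size of $g$, since a reduction from the composed problem must encode a copy of $g$ for every bit of $z$. The other is the number of rounds. In one-way and streaming applications the hardness often comes from limited interaction, so the simulation should not add adaptivity.

\subsection{Prior work and the gadget constraint}
One line of work fixes the outer function and allows a general inner function. It includes direct sums~\cite{BBCR10,BR11} and the Gap-Majority lemma of Sawettamalya and Yu~\cite{SY26}. The round-preserving form of that lemma first lost an additive $O(\log n)$, which Wang~\cite{Wan26} and Sawettamalya~\cite{Saw26a} reduced to a constant. Sawettamalya~\cite{Saw26b} also treats symmetric outer functions and gives a general bound in terms of total influence.

The other line fixes the inner function and allows every outer problem. Following the deterministic theorem of Raz and McKenzie~\cite{RM99}, G\"o\"os, Pitassi and Watson~\cite{GPW17} lifted randomized query complexity with an index gadget of polynomial size. Chattopadhyay, Filmus, Koroth, Meir and Pitassi~\cite{CFKMP21} did so with gadgets on $\Theta(\log n)$ bits. Their simulation also turns rounds of communication into rounds of queries, a correspondence used earlier in~\cite{dRNV16}. These theorems lose only constant factors, but the gadget grows with $n$. Reducing it to constant size is a well-known open problem; see~\cite{ABK21,BK23}.

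Constant-size gadgets are known to lift weaker measures, including approximate degree~\cite{She11}, critical block sensitivity~\cite{GP18} and the classical adversary bound~\cite{ABK21}. For total Boolean functions these are polynomially related to query complexity. They do not characterize it for partial functions and relations, and they do not account for rounds. For a single message, Mande, Sanyal and Sherif~\cite{MSS22} obtained constant-size lifting for total functions, and for partial functions in the deterministic model.

\subsection{Main results}
An \emph{$r$-round protocol} has $r$ alternating messages, followed by a terminal message from the receiver of the $r$th one. Its cost is the maximum total length of these $r+1$ messages. Its output is determined by the messages and the public coins. For a Boolean function this is the convention of~\cite{SY26,Wan26}, with the answer counted as one bit. An \emph{$r$-round query algorithm} reads its input in $r$ batches, each chosen after the previous answers are known.

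\begin{theorem}\label{thm:main}
For every $r\ge1$ there are a gadget $g$ with $b=2^{O(r)}$ input bits per player, an exponent $\kappa=2^{O(r)}$ and a constant $K$ with the following property. Let $n\ge1$ and $0<\delta<1$, and let $\Pi$ be a randomized $r$-round protocol of cost $C$ on the inputs of $g^n$. There is a randomized $r$-round algorithm with at most
\[
\bigl(K(C+1)/\delta\bigr)^{\kappa}
\]
queries that, for every $z\in\{\pm1\}^n$, samples within total variation distance $\delta$ the public coins and transcript of $\Pi$ on a uniformly random input from $(g^n)^{-1}(z)$.
\end{theorem}

Write $\Rcc_{r,\varepsilon}$ and $\Rdt_{r,\varepsilon}$ for $r$-round randomized communication and query complexity with error $\varepsilon$.

\begin{corollary}\label{cor:lifting}
With $g,b,\kappa,K$ as above, every partial function or search problem $S$ on $n$ bits satisfies
\[
\frac{\delta}{K}\,\Rdt_{r,\varepsilon+\delta}(S)^{1/\kappa}-1
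\le \Rcc_{r,\varepsilon}(S\circ g^n)
\le (b+1)\,\Rdt_{r,\varepsilon}(S).
\]
The lower bound remains true if $g$ is replaced by any total function of VC dimension at least $2^b$.
\end{corollary}

In particular, index, inner product and disjointness gadgets of sufficiently large constant size all work. For $r=1$, one-way randomized communication is polynomially equivalent to nonadaptive randomized query complexity. Section~\ref{sec:consequences} extends the lower bound to information cost.

The loss in Theorem~\ref{thm:main} is polynomial, and both the gadget and the exponent depend on $r$. Constant-size randomized lifting for an unbounded number of rounds is not resolved here, and neither is lifting with linear loss.

\subsection{Proof overview}
After the first message, Alice's input is no longer uniform. With a large gadget, one fixes a few coordinates and the others have negligible effect on Bob. This fails for a constant gadget. A one-bit majority gives every coordinate a bias of order $n^{-1/2}$, and Bob can detect the combined effect.

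We remove the coordinates one at a time. Suppose the bias of coordinate $i$, given the later coordinates, has mean square $\eta$. With probability $p=\operatorname{poly}(C/\delta)\,\eta$ we query $z_i$, publish a random sign that reflects the bias, and let Bob tilt his future messages accordingly. The tilt is amplified so that its average reproduces the effect of the bias. Otherwise the players receive a fresh, unbiased copy of the gadget.

Two things must be controlled. First, the bias may be large on a rare set of inputs. Before each step we refine the distribution of Alice's input so as to minimize a potential. Every piece then satisfies a logarithmic Sobolev inequality. Since Bob's input depends only on a random part of Alice's, hypercontractivity makes rare biases negligible for him. Second, the published signs affect the later coordinates. On Alice's side this is paid for by the same potential. On Bob's side it is paid for by the entropy gained when one level of the gadget is removed. Three levels are used per message.

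Several ingredients come from earlier work. Peeling coordinates under a telescoping quadratic bound follows~\cite{SY26,Wan26}. The refinement plays the role of the density-restoring partitions of~\cite{GLMWZ16,GPW17}, and choosing it by a convex envelope is a familiar device in information theory~\cite{Nai13}. The passage from a logarithmic Sobolev inequality to hypercontractivity adapts Gross's argument~\cite{Gro75}. Hellinger estimates for a single coordinate go back to~\cite{BJKS04}, and trading a small bias for a rare exact query appears in the study of noisy query algorithms~\cite{BB20}.

\section{Preliminaries}\label{sec:prelim}
Logarithms are natural. Expectations over an alphabet are uniform unless stated otherwise, and densities are relative to the uniform distribution. We write $\Ent(\varphi)=\E\varphi\log\varphi-\E\varphi\log\E\varphi$. The letter $K$ denotes a constant depending only on $r$, which may change from line to line.

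Put $m=64$. Let $\X_0=\{\pm1\}$ and $g_0(x,y)=xy$, and define
\[
\X_{d+1}=[m]\times\X_d^m,\qquad
g_{d+1}\bigl((j,x_1,\ldots,x_m),(k,y_1,\ldots,y_m)\bigr)=g_d(x_k,y_j).
\]
We call $j$ and $k$ the \emph{pointers}. We identify $\X_d$ with $\{\pm1\}^{b_d}$, where $b_d\le2\cdot64^d$. The gadget in Theorem~\ref{thm:main} is $g_{3r}$.

Each $g_d$ is symmetric and has zero row sums. Hence the uniform distribution $\mu_{d,z}$ on $g_d^{-1}(z)$ has density $1+zg_d$ and uniform marginals. For a string $z$, the same notation denotes the product distribution.

\begin{lemma}\label{lem:gadget}
Let $d\ge0$ and $z\in\{\pm1\}$.
\begin{enumerate}[label=(\roman*)]
\item Under $\mu_{d+1,z}$, given Alice's input $(j,x_1,\ldots,x_m)$, the pointer $k$ is uniform. The entry $y_j$ is drawn from $\mu_{d,z}(\cdot\mid x_k)$, and Bob's other entries are independent and uniform.
\item Let $\Gamma=(x_{kj},y_{kj})_{k,j\in[m]}$ be a \emph{grid} of independent samples from $\mu_{d,z}$. If $j,k$ are independent uniform pointers, then the pair $(j,(x_{k'j})_{k'})$, $(k,(y_{kj'})_{j'})$ has law $\mu_{d+1,z}$.
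\item The operator $(g_{d+1}w)(x)=\E_y g_{d+1}(x,y)w(y)$ has $L_2$ norm at most $1/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements follow from the definition. For the third, put $w_{kj}=\E[w\mid k,y_j]-\E[w\mid k]$. Then
\[
(g_{d+1}w)(j,x_1,\ldots,x_m)=\frac1m\sum_k(g_dw_{kj})(x_k).
\]
The summands are orthogonal, and $g_d$ has norm at most one. For fixed $k$, the functions $w_{kj}$ are orthogonal projections of $w(k,\cdot)$ onto orthogonal subspaces. So $\|g_{d+1}w\|_2^2\le m^{-3}\sum_{k,j}\|w_{kj}\|_2^2\le m^{-2}\|w\|_2^2$.
\end{proof}

We also need an entropy estimate.

\begin{lemma}\label{lem:entropy}
Let $P$ and $P(1+\zeta)$ be distributions on at most $e^L$ points, where $L\ge2$. Then
\[
H(P(1+\zeta))=H(P)+\E_P[\zeta\log(1/P)]-R,\qquad 0\le R\le\E_P\zeta^2,
\]
and $\|\log(1/P)\|_{L_2(P)}\le2L$.
\end{lemma}
\begin{proof}
The remainder is $R=\KL(P(1+\zeta)\,\|\,P)$, which is at most the $\chi^2$ divergence. The norm bound follows from $\Pr_P[\log(1/P)>L+t]\le e^{-t}$.
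\end{proof}

\section{Proof of the lifting theorem}\label{sec:proof}
The main step removes one message. For $z\in\{\pm1\}^n$, let $z^+$ be the string in which each bit of $z$ is repeated $m^2$ times.

\begin{lemma}[Round elimination]\label{lem:round}
Let $0\le d\le3r-3$, $1\le\ell\le r$, $L\ge2$ and $0<\delta<1$. Let $\Pi$ be a private-coin protocol on $\X_{d+3}^n\times\X_{d+3}^n$ with $\ell+1$ messages and at most $e^L$ transcripts. One can sample, without access to $z$, a message $M$, a set $T\subseteq[n]$ and a family $(\Pi_w)_{w\in\{\pm1\}^T}$ of private-coin protocols such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item Each $\Pi_w$ has inputs in $\X_d^{m^2n}$, has $\ell$ messages and has at most $e^L$ transcripts.
\item For every $z$, the message $M$ followed by the transcript of $\Pi_{z_T}$ under $\mu_{d,z^+}$ is within total variation distance $\delta$ of the transcript of $\Pi$ under $\mu_{d+3,z}$.
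\item $\E|T|\le(KL/\delta)^{O(b_{3r})}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sample the public coins and put $L=C+2$. Apply Lemma~\ref{lem:round} $r$ times with error $\delta/(2r)$, querying $T$ in one batch each time. A query to a repeated bit is answered by reading the original bit. One message remains. Its law does not depend on $z$, because its sender's input is uniform. Abort if the number of queries would exceed $2/\delta$ times the bound on its expectation. By Markov's inequality this adds at most $\delta/2$ to the error.
\end{proof}

The rest of the section proves Lemma~\ref{lem:round}. By symmetry, Alice speaks first. We write $\X=\X_{d+1}$ and $g=g_{d+1}$, and we call an element of $\X^m$ a \emph{row}.

\subsection{A potential for the first message}
Let $X$ have distribution $\pi$ on a Boolean cube. For a bit $e$ and a set $R$ of bits, put
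\[
J_e(\pi)=\E\bigl(\E[X_e\mid X_{-e}]\bigr)^2,\qquad J_R(\pi)=\sum_{e\in R}J_e(\pi).
\]
Let $J(\pi)$ be the sum over all bits. Let $D(\pi)$ be the relative entropy of $\pi$ with respect to the uniform distribution, and write $D(X_R\mid Y)$ for the average relative entropy of $X_R$ given $Y$. For one bit, $J_e/2\le D(X_e\mid X_{-e})\le J_e$. Since conditioning reduces entropy,
\begin{equation}\label{eq:block}
D(X_R)\le D(X_R\mid X_{R^c})\le J_R(\pi).
\end{equation}
Our potential is
\[
\Phi(\pi)=J(\pi)-\tfrac12D(\pi).
\]
By~\eqref{eq:block}, $0\le\Phi\le J$.

Let $O$ be a randomized observation of $X$. Given $X_{-e}$, let $\pi_\pm$ be the probabilities of $X_e=\pm1$, and let $P_\pm$ be the corresponding laws of $O$. Bayes' rule gives
\begin{equation}\label{eq:chi}
\E J_e(\pi\mid O)-J_e(\pi)
=\E\left[4\pi_+^2\pi_-^2\sum_o\frac{(P_+(o)-P_-(o))^2}{\pi_+P_+(o)+\pi_-P_-(o)}\right].
\end{equation}

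Call $\pi$ \emph{regular} if every $\varphi\ge0$ satisfies
\begin{equation}\label{eq:lsi}
\Ent_\pi(\varphi)\le16\sum_e\E\Var\bigl(\sqrt\varphi\mid X_{-e}\bigr).
\end{equation}

\begin{lemma}\label{lem:regular}
Every $\pi$ is a finite mixture of regular distributions whose average potential is at most $\Phi(\pi)$.
\end{lemma}
\begin{proof}
The function $\Phi$ is continuous on the simplex. By compactness and Carath\'eodory's theorem, some finite mixture representing $\pi$ minimizes the average potential. Let $\pi'$ be one of its components, and let $\varphi\ge0$. For small $t>0$, split $\pi'$ by a bit $O$ that equals one with probability $t\varphi(X)$.

The average of $D$ increases by $I(O:X)\ge t\Ent_{\pi'}(\varphi)$. Write $\varphi_\pm$ for the values of $\varphi$ at $X_e=\pm1$. By~\eqref{eq:chi}, the average of $J_e$ increases by
\[
t\,\E\frac{4\pi_+^2\pi_-^2(\varphi_+-\varphi_-)^2}{\pi_+\varphi_++\pi_-\varphi_-}+O(t^2)
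\le8t\,\E\,\pi_+\pi_-\bigl(\sqrt{\varphi_+}-\sqrt{\varphi_-}\bigr)^2+O(t^2).
\]
Here we used $\pi_+\varphi_++\pi_-\varphi_-\ge\pi_+\pi_-(\varphi_++\varphi_-)$. The last expectation is $\E\Var(\sqrt\varphi\mid X_{-e})$. The split cannot decrease the average potential, so letting $t\to0$ gives~\eqref{eq:lsi}.
\end{proof}

Regularity is used through the next lemma, which is proved in Appendix~\ref{app:hyper}.

\begin{lemma}\label{lem:hyper}
There is $\gamma\in(0,1/2]$ with $1/\gamma=O(b_{d+1})$ such that the following holds. Let $X=(X_{i,c})$ be an array of any number of rows with a regular distribution. Let the pointers $k_i\in[m]$ be uniform and independent of each other and of $X$. Then every $\varphi(X)\ge0$ satisfies
\[
\bigl\|\E[\varphi\mid k,(X_{i,k_i})_i]\bigr\|_2\le\|\varphi\|_{2-\gamma}.
\]
\end{lemma}

\subsection{Estimates for one coordinate}\label{sec:one}
Consider a private-coin protocol on $\X\times\X$ with at most $r$ messages and at most $e^L$ transcripts. Its transcript law factors as $\Pi_{xy}(\tau)=F_x(\tau)G_y(\tau)$, where each factor is the product of one player's conditional message probabilities. For a function $\varphi$ on $\X\times\X$, put $\Pi[\varphi]=\E_{x,y}\varphi(x,y)\Pi_{xy}$.

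Let $P^\circ=\Pi[1]$ be the transcript law on independent uniform inputs, and write $\E^\circ$ for expectation under it. On its support,
\[
\Pi_{xy}=P^\circ(1+f_x)(1+h_y),\qquad f_x=\frac{F_x}{\E F}-1,\quad h_y=\frac{G_y}{\E G}-1.
\]
Define functions of the transcript by
\[
\alpha=\Var_x\sqrt{1+f_x},\qquad \beta=\Var_y\sqrt{1+h_y},\qquad
\xi(a)=\E_y g(a,y)h_y\quad(a\in\X).
\]
The \emph{variation} of the protocol is $V=\E^\circ(\alpha+\beta)\le2$. We can write
\begin{equation}\label{eq:roots}
\sqrt{1+f_x}=\sqrt{1-\alpha}+w_A(x),\qquad \sqrt{1+h_y}=\sqrt{1-\beta}+w_B(y),
\end{equation}
where $w_A,w_B$ have mean zero and squared norms $\alpha,\beta$. The alphabet has constant size, so $|f_x|\le K\sqrt\alpha$ and $|h_y|,|\xi(a)|\le K\sqrt\beta$.

\begin{lemma}\label{lem:local}
The following estimates hold.
\begin{enumerate}[label=(\roman*)]
\item For all $x,y$, we have $\|\Pi_{xy}-P^\circ\|_1\le K\sqrt V$ and $|H(\Pi_{xy})-H(P^\circ)|\le KL\sqrt V$.
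\item For every function $s$ of Alice's input, $\|\Pi[sg]-P^\circ\,\E_as(a)\xi(a)\|_1\le K\|s\|_\infty V$. In particular, $\|\Pi[g]\|_1\le KV$.
\item Let $\Pi_\Gamma$ be the transcript law given a grid $\Gamma$, when the players choose their pointers privately as in Lemma~\ref{lem:gadget}(ii). With $\mu=\mu_{d+1,z}$,
\[
\E_\Gamma H(\Pi_\Gamma)\ge\E_\mu H(\Pi_{xy})+V/8.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The ratio $\Pi_{xy}/P^\circ$ is within $K\sqrt{\alpha+\beta}$ of one, so (i) follows from Lemma~\ref{lem:entropy}. For (ii), we have $\Pi[sg]=P^\circ\,\E_as(a)(1+f_a)\xi(a)$ and $|f_a\xi(a)|\le K(\alpha+\beta)$. The special case uses $\E_a\xi(a)=0$.

For (iii), consider the vector $\phi=\sqrt{\Pi_{xy}}$, indexed by transcripts. Relative entropy dominates the squared Euclidean distance between square roots. Hence
\[
\E H(\Pi_\Gamma)-\E_\mu H(\Pi_{xy})=\E\KL(\Pi_{xy}\,\|\,\Pi_\Gamma)\ge\E\Var(\phi\mid\Gamma).
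\]
For fixed pointers, $\phi$ depends on one row and one column of $\Gamma$. Take its orthogonal (Efron--Stein) decomposition over the independent cells. A component on a nonempty set of cells is nonzero for at most a $2/m$ fraction of the pointer pairs. By Cauchy--Schwarz, $\Var\E[\phi\mid\Gamma]\le(2/m)\Var\phi$. Thus $\E\Var(\phi\mid\Gamma)\ge\frac12\Var\phi$.

Finally, \eqref{eq:roots} gives
\[
\Var\phi=1-\E^\circ\Bigl(\sqrt{(1-\alpha)(1-\beta)}+z\,\E_{x,y}\,g(x,y)w_A(x)w_B(y)\Bigr)^2.
\]
The bracket is nonnegative. By Lemma~\ref{lem:gadget}(iii), it is at most $1-(\alpha+\beta)/4$. So $\Var\phi\ge V/4$.
\end{proof}

The next lemma lets Bob amplify most of $\xi$ without changing the order or the set of messages.

\begin{lemma}\label{lem:tilt}
For every $\Lambda>0$ there are functions $\tilde\xi(a)$ of the transcript such that
\[
\E_a\E^\circ|\xi(a)-\tilde\xi(a)|\le KV/\Lambda,\qquad
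\E_a\E^\circ\tilde\xi(a)^2\le(4/m^2+4r\Lambda)V.
\]
Moreover, for $a\in\X$ and $|\theta|\le1/(4r\Lambda)$, the function $P^\circ(1+\theta\tilde\xi(a))$ is the transcript law of a protocol without inputs. In it, Alice uses her old strategy on a private uniform $x$. Bob's strategy is determined by his old strategy, $a$, $\Lambda$ and $\theta$.
\end{lemma}
\begin{proof}
Fix $a$. Under $P^\circ$, the variable $\xi(a)$ is the posterior mean of $g(a,y)$. Its conditional expectations given the successive messages form a martingale starting at zero. This martingale moves only on Bob's messages and depends only on his strategy. Let $\Delta_j$ be its increments, and put
\[
\tilde\Delta_j=\Delta_j\mathbf 1_{|\Delta_j|\le\Lambda}
-\E^\circ\bigl[\Delta_j\mathbf 1_{|\Delta_j|\le\Lambda}\mid\text{first $j-1$ messages}\bigr].
\]
Let $S_j=\tilde\Delta_1+\cdots+\tilde\Delta_j$, and let $\tilde\xi(a)$ be the final sum. Then $|\theta S_j|\le1/2$. Bob starts from his strategy on a private uniform $y$, and multiplies the conditional probability of message $j$ by $(1+\theta S_j)/(1+\theta S_{j-1})$. These factors preserve normalization, and their product is $1+\theta\tilde\xi(a)$.

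For the first bound,
\[
\E^\circ|\xi-\tilde\xi|\le2\sum_j\E^\circ|\Delta_j|\mathbf 1_{|\Delta_j|>\Lambda}
\le\frac2\Lambda\E^\circ\xi^2\le\frac{KV}\Lambda.
\]
For the second, \eqref{eq:roots} gives $\xi=\xi'+\xi''$, where $\xi'=2\sqrt{1-\beta}\,gw_B$ and $\xi''=g(w_B^2)$. We have $\E_a\xi'(a)^2\le4\beta/m^2$ and $|\xi''(a)|\le\beta$. Split $\Delta_j=\Delta_j'+\Delta_j''$ accordingly. When $|\Delta_j|\le\Lambda$, we have $\Delta_j^2\le(\Delta_j')^2+2\Lambda|\Delta_j''|$. Since $\E^\circ|\Delta_j''|\le2\E^\circ|\xi''|$, orthogonality of martingale increments yields
\[
\E^\circ\tilde\xi^2\le\E^\circ(\xi')^2+4r\Lambda\,\E^\circ|\xi''|.
\]
Averaging over $a$ completes the proof.
\end{proof}

\subsection{The peeling process}
Fix $z$, and let $k_1,\ldots,k_n\in[m]$ be independent and uniform. We construct a sequence of experiments, indexed by $i=1,\ldots,n+1$.

Experiment $i$ has a public \emph{record} $\omega$, which contains the first message $M$. Its law does not depend on $z$, and it is independent of $k_i,\ldots,k_n$. The record determines a distribution $\pi$ on rows $i,\ldots,n$ and two disjoint sets $T,U\subseteq[i-1]$. Together with $k_i,\ldots,k_n$ and $z_T$, it also determines a private-coin protocol for the remaining $\ell$ messages. The inputs to that protocol are generated as follows.
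\begin{itemize}
\item An auxiliary array $X$ is drawn from $\pi$.
\item For $i'\ge i$, Alice receives $x_{i'}=X_{i',k_{i'}}$ and Bob receives $y_{i'}\sim\mu_{d+1,z_{i'}}(\cdot\mid x_{i'})$.
\item For $i'\in U$, the players receive their halves of an independent grid for $z_{i'}$.
\end{itemize}
The outcome is $(M,\tau)$, where $\tau$ is the transcript. Put
\[
\mathcal H_i=H(\tau\mid\omega,k,\text{inputs}),
\]
so that $0\le\mathcal H_i\le L$. To \emph{append} an observation of $X$ is to add it to the record and replace $\pi$ by the conditional law. This does not change the joint law of the old record and the inputs.

\paragraph{The first experiment.}
Run $\Pi$ under $\mu_{d+3,z}$. Put into the record $M$ and both players' outer pointers in every coordinate. Bob's pointer selects an entry $Y_i\in\X_{d+2}$ of Alice's $i$th input. This entry consists of a pointer and a row. Put the pointer into the record as well, and call the row $X_i$. Let $k_i$ be the pointer of the corresponding entry of Bob's input.

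By two applications of Lemma~\ref{lem:gadget}(i), Bob's input is generated from the pointers, the values $x_i=X_{i,k_i}$ and independent noise. Its only nonuniform part is $(y_i)_i$, and he can sample the rest privately. Alice can sample the rest of her input and her private coins from their law given the record, $k$ and $(x_i)_i$. So the outcome of the first experiment has exactly the law of the transcript of $\Pi$.

The initial potential is small:
\begin{equation}\label{eq:initial}
\E\Phi(\pi)\le\E J(\pi)\le2b_{d+2}L.
\end{equation}
To see this, condition throughout on the outer pointers. Let $Y_i'$ be an entry of Alice's $i$th input chosen uniformly among the $m-1$ unselected ones, and condition on its position too. By symmetry and the independence of the entries,
\[
I(M:Y_i\mid Y_{-i})=I(M:Y_i'\mid Y_{-i})\le I(M:Y_i'\mid Y,Y'_{<i})
\]
on average over the positions. The right sides sum to at most $H(M)\le L$. Each bit $e$ of $X_i$ satisfies $\E J_e(\pi)\le2I(M:Y_i\mid Y_{-i})$, which proves~\eqref{eq:initial}.

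\paragraph{One step.}
Fix a parameter $Q\ge16$. Starting from experiment $i$, first append the component label from Lemma~\ref{lem:regular}. Now $\pi$ is regular, the expected potential has not increased, and $\mathcal H_i$ is unchanged. Then add $k_i$ to the record.

Let $1+s$ be the conditional density of $x_i$ given the full later rows $X_{>i}$. Thus $s$ is a function on $\X$ that depends on $X_{>i}$. Define its \emph{energy} by
\[
\eta=\E_\pi\|s\|_\infty^2.
\]

If $\eta>Q^{-7}$, call the step \emph{heavy}. Append the whole row $X_i$ and add $i$ to $T$. Bob samples $y_i$ privately from $x_i$ and $z_i$, and the players run the old protocol. The law of the outcome is unchanged. The conditional entropy does not decrease, since $y_i$ is no longer conditioned on.

Otherwise the step is \emph{light}. Put
\[
t=\sqrt{Q\eta},\qquad\lambda=Qt,\qquad p=\frac{\lambda^2}{16},\qquad\Lambda=\frac\lambda{64r}.
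\]
Then $t\le\lambda\le Q^{-2}$, $p\le Q^3\eta$ and $p^2\le\eta/Q$. Write $[\,\cdot\,]_t$ for clipping to the interval $[-t,t]$.

Let $u,v$ be Alice's and Bob's inputs outside coordinate $i$. With the record and the pointers fixed, define
\[
\bar s=\E[s\mid u],\qquad \bar s_t=\E\bigl[[s]_t\mid u\bigr],\qquad\rho=\min\{1,\|\bar s\|_\infty\}.
\]
Alice can compute these quantities. Given $(u,v)$, the pair $(x_i,y_i)$ has density $(1+\bar s(x))(1+z_ig(x,y))$. Fixing $(u,v)$ leaves a protocol on this one coordinate, to which Section~\ref{sec:one} applies. Denote its variation by $V$.

A public coin now chooses between two branches.
\begin{itemize}
\item \emph{Fresh branch, with probability $1-p$.} Add $i$ to $U$. The players use their grid and private pointers to generate $(x',y)\sim\mu_{d+1,z_i}$. With probability $1-\rho$ Alice puts $x=x'$. Otherwise she draws $x$ from the density $1+\bar s/\rho$. They run the old protocol with $(x_i,y_i)=(x,y)$.
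\item \emph{Query branch, with probability $p$.} Add $i$ to $T$. Append a uniform $a\in\X$ and a sign $\sigma$ with $\E[\sigma\mid X,a]=[s(a)]_t/\lambda$. The players run the protocol of Lemma~\ref{lem:tilt} with $\theta=16\sigma z_i/\lambda$.
\end{itemize}
In both branches, row $i$ is averaged out of $\pi$. When $\eta=0$, only the fresh branch occurs.

The function $1+\bar s/\rho$ is nonnegative, because either $\rho=\|\bar s\|_\infty$ or $\rho=1$. Also $|\theta|=1/(4r\Lambda)$, as the lemma requires. Alice's new strategy does not use $v$, and Bob's does not use $u$. Nothing added to the record depends on $z$ or on $k_{>i}$. We have therefore defined experiment $i+1$.

Below, a subscript $i$ denotes the value of a quantity at step $i$. Quantities defined only for light steps are zero at heavy steps.

\subsection{The two telescopes}
The first telescope bounds the total energy.

\begin{lemma}\label{lem:energy}
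$\sum_i\E\eta_i\le KL$.
\end{lemma}
\begin{proof}
Consider step $i$ after $\pi$ has been made regular and $k_i$ has been revealed. Let $R$ be the set of bits in row $i$, and let $\pi'$ be the resulting distribution of the later rows. We claim that
\begin{equation}\label{eq:phi-step}
\E\Phi(\pi')\le\Phi(\pi)-J_R(\pi)/2.
\end{equation}
In a heavy step, $\E D(\pi')=D(\pi)-D(X_R)$. In a light step, convexity gives $\E D(\pi')\ge D(\pi)-D(X_R\mid X_{R^c})$. By~\eqref{eq:block}, both are at least $D(\pi)-J_R(\pi)$. It therefore suffices to show that $\E J_e(\pi')\le J_e(\pi)$ for every bit $e$ in a later row. In a heavy step this is an equality.

For a light step, apply~\eqref{eq:chi} to the marginal law of the later rows. Observing all of row $i$ raises $J_e$ to $J_e(\pi)$ on average, and observing only $x_i$ raises it by no more. We compare the observation $x_i$ with the observation consisting of the branch, $a$ and $\sigma$.

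Let $s_\pm$ be the values of $s$ when $X_e=\pm1$, with the other bits of the later rows fixed. For $x_i$, the sum in~\eqref{eq:chi} is at least
\[
\E_a\frac{(s_+(a)-s_-(a))^2}{1+\max\{s_+(a),s_-(a)\}}
\ge\frac18\,\E_a\bigl([s_+(a)]_t-[s_-(a)]_t\bigr)^2.
\]
This inequality holds for each $a$. It is immediate if both values are at most $1$. If one exceeds $1$ and the other is at least $1/2$, the right side vanishes because $t\le1/2$. In the remaining case the left side is at least $1/8$, and the right side is at most $1/8$.

The sign has bias at most $1/Q\le1/2$. So for the second observation, the sum in~\eqref{eq:chi} is at most
\[
\frac43\cdot\frac p{\lambda^2}\,\E_a\bigl([s_+(a)]_t-[s_-(a)]_t\bigr)^2.
\]
The coefficient is $1/12$, which proves~\eqref{eq:phi-step}.

Pinsker's inequality and~\eqref{eq:block} give $\eta\le K\,D(X_R\mid X_{R^c})\le KJ_R(\pi)$. Sum~\eqref{eq:phi-step} over the steps and use~\eqref{eq:initial}.
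\end{proof}

The second telescope bounds the total variation of the remaining messages. The bound does not depend on $Q$.

\begin{lemma}\label{lem:variation}
$\sum_i\E V_i\le KL^3$.
\end{lemma}
\begin{proof}
Consider a light step. Fix the record before the branch is chosen, the pointers and $(u,v)$. Put $\hat\rho=\E[\|s\|_\infty\mid u]$, so that $\hat\rho$ bounds $\rho$, $\|\bar s\|_\infty$ and $\|\bar s_t\|_\infty$. Write $H_0=\E_\mu H(\Pi_{xy})$, where $\mu=\mu_{d+1,z_i}$.

Before the step, the conditional entropy is $\E_\mu(1+\bar s(x))H(\Pi_{xy})$. Since $\bar s$ has mean zero, Lemma~\ref{lem:local}(i) bounds it by $H_0+KL\hat\rho\sqrt V$.

In the fresh branch, the transcript law given the grid is $(1-\rho)\Pi_\Gamma$ plus $\rho$ times a mixture of the laws $\Pi_{xy}$. By concavity of entropy and Lemma~\ref{lem:local}, its expected entropy is at least
\[
(1-\rho)(H_0+V/8)+\rho(H_0-KL\sqrt V)\ge H_0+V/8-KL\hat\rho\sqrt V.
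\]

In the query branch, the transcript law is $P^\circ(1+\theta\tilde\xi(a))$. Given $u$ and $a$, the sign has mean $\bar s_t(a)/\lambda$. Hence
\begin{equation}\label{eq:calibration}
p\,\E[\theta\mid u,a]=z_i\bar s_t(a),\qquad p\theta^2=16.
\end{equation}
By Lemmas~\ref{lem:entropy} and~\ref{lem:tilt}, the expected entropy in this branch, multiplied by $p$, is at least
\[
pH(P^\circ)-KL\hat\rho\sqrt V-16\left(\frac4{m^2}+4r\Lambda\right)V.
\]
The last term equals $(1/64+\lambda)V$, and $H(P^\circ)\ge H_0-KL\sqrt V$.

Since $(1-p)/8-1/64-\lambda\ge1/16$, the conditional entropy increases by at least
\[
\frac V{16}-KL(\hat\rho+p)\sqrt V\ge\frac V{32}-KL^2(\hat\rho^2+p^2).
\]
Averaging gives $\mathcal H_{i+1}-\mathcal H_i\ge\E V_i/32-KL^2\,\E\eta_i$, because $\E\hat\rho^2\le\eta$ and $p^2\le\eta$. The left sides sum to at most $L$, and Lemma~\ref{lem:energy} finishes the proof.
\end{proof}

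\subsection{From energy to queries and error}
Heavy steps are exact. For a light step, condition as in the last proof. The old transcript law is
\[
P=\Pi[1+\bar s+z_ig+z_i\bar sg].
\]
In the fresh branch, $(x,y)$ has density $1+\bar s(x)+(1-\rho)z_ig(x,y)$. By~\eqref{eq:calibration}, the new transcript law is therefore
\[
P'=(1-p)\,\Pi[1+\bar s+(1-\rho)z_ig]+pP^\circ+z_iP^\circ\,\E_a\bar s_t(a)\tilde\xi(a).
\]
Subtracting,
\begin{equation}\label{eq:difference}
P-P'=p\,\Pi[\bar s]+z_i(p+\rho-p\rho)\,\Pi[g]
+z_i\Bigl(\Pi[\bar sg]-P^\circ\,\E_a\bar s_t(a)\tilde\xi(a)\Bigr).
\end{equation}

Let $\varphi=\|s\|_\infty\mathbf 1_{\|s\|_\infty>t}$ and $\bar\varphi=\E[\varphi\mid u]$. Then $\|\bar s_t\|_\infty\le t$ and $\|\bar s-\bar s_t\|_\infty\le\bar\varphi$. In particular, $\rho\le\|\bar s\|_\infty\le t+\bar\varphi$.

By Lemma~\ref{lem:local}, the first two terms of~\eqref{eq:difference} have $\ell_1$ norm at most $Kp\sqrt V+K(p+t+\bar\varphi)V$. In the last term we make three replacements.
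\begin{itemize}
\item Replacing $\Pi[\bar sg]$ by $P^\circ\,\E_a\bar s(a)\xi(a)$ costs $K(t+\bar\varphi)V$, by Lemma~\ref{lem:local}(ii).
\item Replacing $\bar s$ by $\bar s_t$ costs $K\bar\varphi\sqrt V$.
\item Replacing $\xi$ by $\tilde\xi$ costs $KtV/\Lambda\le KV/Q$, by Lemma~\ref{lem:tilt}.
\end{itemize}
Since $V\le2$ and $t\le1/Q$,
\begin{equation}\label{eq:error}
\|P-P'\|_1\le K(p+\bar\varphi)\sqrt V+KV/Q.
\end{equation}

It remains to bound $\bar\varphi$. The function $\varphi$ depends only on the later rows, and their pointers are independent of the record. Lemma~\ref{lem:hyper}, followed by Jensen's inequality to remove the conditioning on row $i$, gives
\[
\E\bar\varphi^2\le\|\varphi\|_{2-\gamma}^2
\le\bigl(t^{-\gamma}\eta\bigr)^{2/(2-\gamma)}
=Q^{-\gamma/(2-\gamma)}\eta\le Q^{-\gamma/2}\eta.
\]
Now sum~\eqref{eq:error} over the steps. By Cauchy--Schwarz and Lemmas~\ref{lem:energy} and~\ref{lem:variation}, the outcomes of the first and last experiments differ in total variation by at most
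\[
K\sqrt{Q^{-\gamma/2}L\cdot L^3}+KL^3/Q\le KL^3Q^{-\gamma/4}.
\]
This is at most $\delta$ for $Q=(KL/\delta)^{12/\gamma}$, with $K$ sufficiently large.

Given $\eta_i$, coordinate $i$ enters $T$ with probability at most $Q^7\eta_i$, whether the step is heavy or light. Hence $\E|T|\le KLQ^7$. In the last experiment no rows remain, and the inputs consist only of independent grids. They can be read from a sample of $\mu_{d,z^+}$ by ignoring the coordinates outside $U$. The record, and with it $M$, $T$ and the family of protocols, is sampled without access to $z$. This proves Lemma~\ref{lem:round}.\qed

\section{Consequences}\label{sec:consequences}

\subsection{Communication complexity}
\begin{proof}[Proof of Corollary~\ref{cor:lifting}]
Apply Theorem~\ref{thm:main} to an optimal protocol and return the output determined by the sampled transcript and coins. On every $z$ the error is at most $\varepsilon+\delta$. This gives the lower bound.

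For the upper bound, run the query algorithm on the public coins. Message $j$ contains the answers to batch $j-1$ and the sender's gadget inputs for batch $j$. The terminal message contains the answers to batch $r$. Each query costs $b+1$ bits.

A total function of VC dimension at least $2^b$ contains every $2^b\times2^b$ sign matrix as a submatrix, with repeated rows or columns allowed. A protocol for the composition with that function therefore restricts to a protocol for $S\circ g^n$.
\end{proof}

\subsection{Information complexity}
The internal information cost of a protocol with inputs $X,Y$, public coins $R$ and nonterminal messages $M$ is $I(M:X\mid Y,R)+I(M:Y\mid X,R)$. For a distribution $\nu$ on $\{\pm1\}^n$, let $\mu_\nu$ be obtained by drawing $z\sim\nu$ and then a uniform element of $(g^n)^{-1}(z)$.

\begin{corollary}\label{cor:information}
Let $g$ and $\kappa$ be as in Theorem~\ref{thm:main}. Let $F$ be a partial Boolean function and let $\nu$ be a distribution on its domain. Suppose an $r$-round protocol computes $F\circ g^n$ under $\mu_\nu$ with error $\varepsilon$ and internal information cost $I$. Then, for every $0<\delta<1$, an $r$-round algorithm computes $F$ under $\nu$ with error at most $\varepsilon+\delta$ and at most $(K(I+1)/\delta^2)^\kappa$ queries.
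\end{corollary}
\begin{proof}
We use the message compression of Jain, Pereszl\'enyi and Yao~\cite[Section~3]{JPY12}, which builds on~\cite{BR11}. It replaces $r$ messages of internal information cost $I$ by $r$ messages of total length $O_r((I+1)/\delta)$. Afterwards the players hold a transcript whose joint law with the inputs and the original public coins is within $\delta/2$ of the original law. The last receiver then samples the one-bit answer and sends it. Apply Theorem~\ref{thm:main} with error $\delta/2$ and average over $z\sim\nu$.
\end{proof}

\section*{AI assistance}
This manuscript, including its proofs, was produced by an AI system. It has not been independently refereed.

\appendix

\section{Hypercontractivity for regular distributions}\label{app:hyper}
We prove Lemma~\ref{lem:hyper}. By continuity we may assume $\varphi>0$. Put $b'=b_{d+1}$. Constants in $O(\cdot)$ are absolute, since $m$ is fixed.

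A \emph{pattern} $w$ assigns to each row a value $w_i\in\{*\}\cup[m]$. It reveals the whole row if $w_i=*$, and only the entry $X_{i,w_i}$ otherwise. Let $\psi_w$ be the conditional expectation of $\varphi$ given what $w$ reveals. For $0\le\theta\le1$, let $W_\theta$ have independent coordinates, each equal to $*$ with probability $1-\theta$ and to each $c\in[m]$ with probability $\theta/m$.

Write $\psi=\psi_{W_\theta}$, and let $\psi_{i\to c}$ be the function obtained by setting the $i$th coordinate of the pattern to $c$. Norms are taken over both $X$ and the pattern. By Jensen's inequality, $\|\psi\|_q$ is nonincreasing in $\theta$ for fixed $q\ge1$. We must bound $\|\psi_{W_1}\|_2$.

For $q\in[3/2,2]$, put $N=\E\psi^q$ and
\[
\Delta_i=\sum_{c\in[m]}\E\bigl(\psi_{i\to*}^{q/2}-\psi_{i\to c}^{q/2}\bigr)^2.
\]
For positive $x,y$ we have
\[
x^q-y^q-qy^{q-1}(x-y)\ge(q-1)\bigl(x^{q/2}-y^{q/2}\bigr)^2.
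\]
Indeed, after scaling to $y=1$ and putting $A=x^{q/2}$, this is the weighted AM--GM inequality $qA^{2/q}\le(2q-2)A+(2-q)A^2$. Since $\psi_{i\to c}$ is a conditional expectation of $\psi_{i\to*}$, the linear term has mean zero. Therefore
\begin{equation}\label{eq:dissipation}
-\partial_\theta N=\sum_i\frac1m\sum_c\E\bigl(\psi_{i\to*}^q-\psi_{i\to c}^q\bigr)
\ge\frac1{2m}\sum_i\Delta_i.
\end{equation}

Next we bound the entropy, for $\theta\in[1/4,1/2]$. Put $h(w)=(\E_X\psi_w^q)^{1/2}$. Then
\[
\Ent(\psi^q)=\E_{W}\Ent_X(\psi_W^q)+\Ent_W(h^2).
\]
Apply~\eqref{eq:lsi} to the first term. For a bit $e$ in row $i$, choose an entry $c$ of that row that does not contain $e$. The function $\psi_{i\to c}$ does not depend on $X_e$, so
\[
\E\Var\bigl(\psi^{q/2}\mid X_{-e},W\bigr)\le\E\bigl(\psi^{q/2}-\psi_{i\to c}^{q/2}\bigr)^2\le4\Delta_i.
\]
The last step is the triangle inequality through $\psi_{i\to*}$. A row has $mb'$ bits, so the first term is $O(b')\sum_i\Delta_i$.

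For the second term, every value of $W_i$ has probability at least $1/(4m)$. On such a one-coordinate space,
\[
\Ent(h^2)\le\frac{\Var(h^2)}{\E h^2}\le16m\Var(h).
\]
By tensorization of entropy, $\Ent_W(h^2)\le16m\sum_i\E\Var(h\mid W_{-i})$. The triangle inequality in $L_2(\pi)$ bounds the $i$th summand by $\Delta_i$. Together with~\eqref{eq:dissipation}, this gives
\[
\Ent(\psi^q)\le B\,(-\partial_\theta N)
\]
for some $B\ge1$ with $B=O(b')$.

Put $\gamma=1/(4B)$. Let $q(\theta)$ increase linearly from $2-\gamma$ at $\theta=1/4$ to $2$ at $\theta=1/2$, so that $q'=1/B$. Then
\[
\frac{d}{d\theta}\log\|\psi\|_{q(\theta)}
=\frac1{qN}\left(\partial_\theta N+\frac{q'}q\Ent(\psi^q)\right)\le0.
\]
Consequently,
\[
\|\psi_{W_1}\|_2\le\|\psi_{W_{1/2}}\|_2\le\|\psi_{W_{1/4}}\|_{2-\gamma}\le\|\varphi\|_{2-\gamma}.
\]
This proves Lemma~\ref{lem:hyper}.\qed

\end{document}
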